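\documentclass{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

\title{Null-controllability of heat equations with odd nonlinear terms\\ by one scalar control in any dimension}
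\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a heat equation with an odd polynomial nonlinearity of degree at least three, on a bounded domain of $\R^d$, forced by a term $h(t)b(x)$. The profile $b$ is fixed and supported in an arbitrarily small set, and the real-valued function $h$ is the only control. If $d\geq2$, the linearized equation is not null-controllable, for any profile and any time. We prove that, for an open dense set of smooth profiles, the nonlinear equation is small-time locally null-controllable, with smooth and small controls. The proof has three steps. First, we build small oscillating trajectories that return to zero up to a negligible error, and along which the scalar input acts like a large family of actuators. Secondly, we deduce an observability inequality with an exponentially small remainder. Finally, a time iteration brings the state exactly to zero.
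\end{abstract}

\tableofcontents

\section{Introduction}

Fix $d\geq1$, a bounded connected open set $\Omega\subset\R^d$ with $C^2$ boundary, and a nonempty open set $\omega$ whose closure lies in $\Omega$.

By the theorems of Lebeau, Robbiano \cite{LR} and Fursikov, Imanuvilov \cite{FI}, the heat equation in $\Omega$ can be steered to zero in any time $T>0$ by a force supported in $\omega$, provided this force may be any function of $(t,x)$. An actuator with a fixed shape only produces forces $h(t)b(x)$. In dimension one, Fattorini and Russell \cite{FR} showed that this is enough, under a lower bound on the Fourier coefficients of $b$. In dimension $d\geq2$ it is never enough, because the eigenvalues of the Laplacian are too dense. We recall this classical obstruction below, and refer to \cite{AI} for a general account.

Odd nonlinear terms are known to compensate for missing controls. Coron, Guerrero, Rosier \cite{CGR} and Coron, Guilleron \cite{CG} treated two and three heat equations with cubic couplings by the return method. Le Balc'h \cite{LB} and Le Balc'h, Takahashi \cite{LBT} constructed controls with regular odd roots. This led in \cite{LBT} to the small-time local null-controllability of
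\begin{equation}\label{eq:cascade}
\partial_ty_1-d_1\Delta y_1=a_{11}y_1^{N_1}+H1_\omega,\qquad
\partial_ty_2-d_2\Delta y_2=a_{21}y_1^{N_2}+a_{22}y_2^{N_3}
\end{equation}
for $a_{21}\neq0$ and $N_2$ odd, although the linearized system is not controllable when $N_2\geq3$. In all these works the control $H$ is still an arbitrary function on $(0,T)\times\omega$.

We ask how far an odd nonlinearity allows one to reduce the control, and we show that one function of time can suffice. The equation is
\begin{equation}\label{eq:main}
\left\{\begin{array}{ll}
\partial_ty-\Delta y=f(y)+h(t)\,b(x)&\text{in }(0,T)\times\Omega,\\
y=0&\text{on }(0,T)\times\partial\Omega,\\
y(0,\cdot)=y_0&\text{in }\Omega,
\end{array}\right.
\end{equation}
where $h(t)\in\R$ is the control and
\begin{equation}\label{eq:f}
f\ \text{is an odd real polynomial of degree}\ N=2n+1\geq3 .
\end{equation}
This includes $f(y)=\pm y^N$ and the Allen--Cahn nonlinearity $y-y^3$.

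\subsection{Main results}

As in \cite{LBT}, solutions are weak solutions in $L^2(0,T;H^1_0(\Omega))\cap H^1(0,T;H^{-1}(\Omega))\cap L^\infty((0,T)\times\Omega)$, where they are unique. We say that \eqref{eq:main} is \emph{smoothly small-time locally null-controllable} if, for all $T>0$, $m\in\N$ and $\kappa>0$, there is $\delta>0$ with the following property. Whenever $\|y_0\|_{L^\infty(\Omega)}\leq\delta$, there is $h\in C^\infty(\R)$, supported in $[0,T]$, such that the solution exists on $[0,T]$ and
\[
\|h\|_{C^m}\leq\kappa,\qquad \|y\|_{L^\infty((0,T)\times\Omega)}\leq\kappa,\qquad y(T,\cdot)=0 .
\]
Let $\cB$ be the space of real $C^\infty$ functions supported in $\overline\omega$, with the $C^\infty$ topology.

\begin{Theorem}\label{th:1}
Assume \eqref{eq:f}. There is an open dense set $\mathcal G\subset\cB$ such that, for every $b\in\mathcal G$, the equation \eqref{eq:main} is smoothly small-time locally null-controllable.
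\end{Theorem}

The following comments discuss the hypotheses and the earlier literature.
\begin{itemize}
\item If $d\geq2$, the condition $N\geq3$ is necessary, even for $L^2$ controls and large times. Indeed, a linear $f$ reduces to $f=0$ by a change of unknown. An eigenfunction orthogonal to $b$ cannot be controlled. If there is none, the Dirichlet eigenvalues $\lambda_k$ are simple. Suppose then that $h$ steers the first eigenfunction to zero. The function $\lambda\mapsto\int_0^Te^{-\lambda(T-t)}h(t)\,dt$ is bounded and holomorphic for $\operatorname{Re}\lambda>0$, and it vanishes at every $\lambda_k$ except $\lambda_1$. The Blaschke condition gives $\sum1/\lambda_k<\infty$, which contradicts Weyl's law.

\item Some profiles must be excluded. If $\Omega$ and $b$ are invariant under a reflection $\sigma$, then $y-y\circ\sigma$ solves a homogeneous linear heat equation with a bounded potential. By backward uniqueness, only symmetric data can be steered to zero.

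\item For $f(y)=-y^N$, uncontrolled solutions satisfy $|y|\leq((N-1)t)^{-1/(N-1)}$. Hence, for $b\in\mathcal G$, all bounded initial data can be steered to zero in one common time.

\item Finite-dimensional forces have mostly been studied by the method of Agrachev and Sarychev \cite{AS}. See \cite{GHM,Ner} for parabolic equations with polynomial nonlinearities, and \cite{BDP} for saturation on manifolds. This method uses large controls and gives approximate controllability. For bilinear heat equations, Duca, Pozzoli and Urbani \cite{DPU} complete it into an exact result in dimension one, where the linearized problem is controllable.

\item Also in dimension one, Beauchard and Marbach \cite{BM} recover with a scalar input infinitely many directions lost by the linearization. Their nonlinearity is built for this purpose and their controls lie in a negative Sobolev space. We know of no earlier exact null-controllability result for \eqref{eq:main} with $d\geq2$, even with finitely many inputs instead of one.

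\item Consider \eqref{eq:cascade} with $a_{11}a_{22}\neq0$ and $N_1,N_3\geq3$ odd. Applying Theorem~\ref{th:1} to the two equations in turn gives local null-controllability with one scalar input in each equation, for any $N_2$. We do not know whether the second input can be removed when $N_2$ is odd.
\end{itemize}

Theorem~\ref{th:1} follows from an explicit criterion, which does not involve the spectrum of $\Omega$. For $b\in\cB$, set
\begin{equation}\label{eq:W}
W_0:=b^{N-1},\qquad W_{j+1}:=\nabla W_0\cdot\nabla W_j\quad(j\geq0).
\end{equation}

\begin{Theorem}\label{th:2}
Assume \eqref{eq:f} and let $b\in\cB$. Suppose that there is a map $v:\overline\Omega\to\R^{d+1}$, whose components are linear combinations of the $W_j$, such that
\begin{equation}\label{eq:H}
|v|\ \text{attains its maximum at exactly one point}\ x_0,\qquad Dv(x_0)\ \text{is injective}.
\end{equation}
Then \eqref{eq:main} is smoothly small-time locally null-controllable.
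\end{Theorem}

\textbf{Strategy of the proof.}
In a linear heat equation, a small potential proportional to $e^{i\nu t}\beta(x)$ multiplies a signal by $\beta$ and raises its time frequency by $\nu$. An input $e^{-iK\nu t}b(x)$ therefore reaches the frequency zero after $K$ interactions, where it produces a source proportional to $b\beta^K$. The other frequencies leave almost nothing behind when the input is switched off smoothly. The source is tiny, but for large $\nu$ it can be computed with a small \emph{relative} error.

We obtain such potentials by linearizing \eqref{eq:main} around a small oscillating trajectory. Since $f$ is odd, this trajectory has no zero frequency, and it returns to $0$ up to an error $e^{-K^2}$. A hierarchy of fast phases allows $\beta$ to be any complex combination of the components of $v$. Under \eqref{eq:H}, the functions $b\beta^K$ detect the spatial frequencies up to order $K$ near $x_0$, and dissipation handles the higher ones. The state can then be reduced by a factor $e^{-cK}$ in a time of order $K^{-3/4}$, and we iterate with $K\to\infty$.

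Several ingredients come from earlier work. Linearizing around a loop is Coron's return method \cite{Cor}, used here with approximate loops. Selecting interactions by resonances is classical in finite dimension \cite{Liu}. The generation of potentials $\nabla\Phi\cdot\nabla\Phi$ by conjugation with $e^\Phi$ is the saturation mechanism of Duca, Nersesyan \cite{DN} and of \cite{DPU}. The final iteration is in the spirit of \cite{LR,LTT}, see also \cite{Mar}. The main new step is Proposition~\ref{pr:block}, which controls an interaction of order $K$ uniformly as $K\to\infty$.

\subsection{Outline of the paper}

Section~\ref{sec:2} collects standard estimates for the heat equation. Section~\ref{sec:3} contains the proof of Theorem~\ref{th:2}. In Section~\ref{sec:4} we show that \eqref{eq:H} holds on an open dense set of profiles, which gives Theorem~\ref{th:1}.

\section{Standard results for the heat equation}\label{sec:2}

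We write $\|\cdot\|_2$ for the norm of $L^2(\Omega)$, and $\|\cdot\|_\infty$ for the supremum norm in all the variables present. The Laplacian always carries Dirichlet conditions.

\subsection{Stability and observability}

\begin{Lemma}\label{le:stab}
There is $C>0$ such that the following holds for $0<\tau\leq1$.
\begin{enumerate}
\item Let $h$ be bounded and let $\widetilde y$ solve \eqref{eq:main} on $(0,\tau)$ with an additional source $e$. If $\|\widetilde y\|_\infty\leq1/2$ and $\|e\|_\infty$ is small enough, then the solution $y$ of \eqref{eq:main} exists on $[0,\tau]$ and $\|y-\widetilde y\|_\infty\leq C\|e\|_\infty$.
\item If $h=0$ and $\|y_0\|_\infty$ is small enough, then $y$ exists on $[0,\tau]$, $\|y\|_\infty\leq C\|y_0\|_\infty$ and $\|y(\tau)\|_\infty\leq C\tau^{-d/4}\|y_0\|_2$.
\end{enumerate}
The smallness thresholds do not depend on $\tau$ or $h$.
\end{Lemma}

\begin{proof}
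Modify $f$ outside $[-1,1]$ to make it globally Lipschitz. The first estimate follows from Duhamel's formula and Gr\"onwall's lemma. The others follow from $|y(t)|\leq e^{Ct}e^{t\Delta}|y_0|$. In both cases $|y|\leq1$, so the modification has no effect.
\end{proof}

The next result is the observability inequality of \cite{FI}, with the dependence on time given in \cite[Theorem 1.2]{FCZ}.

\begin{Theorem}\label{th:FI}
Let $\omega_0\subset\Omega$ be open and nonempty, and let $M>0$. There is $C>0$ such that, for $0<\tau\leq1$ and $\|V\|_\infty\leq M$, every solution of $-\partial_t\psi-\Delta\psi=V\psi$ on $(0,\tau)$ with $\psi(\tau)\in L^2(\Omega)$ satisfies
\[
\|\psi(0)\|_2^2\leq e^{C/\tau}\int_0^\tau\!\!\int_{\omega_0}\psi^2 .
\]
\end{Theorem}

\subsection{Resolvent estimates}

The Dirichlet Laplacian is sectorial in $L^\infty(\Omega)$, see \cite[Corollary 3.1.21]{Lun}. Thus, for real $\nu$ with $|\nu|$ large,
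\begin{equation}\label{eq:resinf}
\|(i\nu-\Delta)^{-1}F\|_\infty\leq C|\nu|^{-1}\|F\|_\infty .
\end{equation}
In $L^2$ we need a weighted estimate with a constant close to $1$, because it will be used $K$ times in a row.

\begin{Lemma}\label{le:res}
Let $\rho\in C^2(\overline\Omega)$ be positive. For $K$ large, $0\leq s\leq K$, $\nu\in\R$ with $|\nu|\geq K^5$, and $u=(i\nu-\Delta)^{-1}F$, we have
\[
|\nu|\,\|\rho^{-s}u\|_2\leq\Big(1+\frac1K\Big)\|\rho^{-s}F\|_2,\qquad
|\nu|^{1/2}\|\rho^{-s}\nabla u\|_2\leq C\|\rho^{-s}F\|_2 .
\]
\end{Lemma}

\begin{proof}
Set $\widetilde u=\rho^{-s}u$ and $\widetilde F=(i\nu-\Delta)\widetilde u$. The imaginary and real parts of the scalar product of $\widetilde F$ with $\widetilde u$ give $|\nu|\|\widetilde u\|_2\leq\|\widetilde F\|_2$ and $|\nu|^{1/2}\|\nabla\widetilde u\|_2\leq\|\widetilde F\|_2$. Moreover $|\widetilde F-\rho^{-s}F|\leq C(K|\nabla\widetilde u|+K^2|\widetilde u|)$. Hence $\|\widetilde F\|_2\leq\|\rho^{-s}F\|_2+CK^{-3/2}\|\widetilde F\|_2$. Since $|\rho^{-s}\nabla u|\leq|\nabla\widetilde u|+CK|\widetilde u|$, both estimates follow.
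\end{proof}

\section{Proof of Theorem~\ref{th:2}}\label{sec:3}

We normalize $v$ by $|v(x_0)|=1$, and we fix $r\geq1$ such that its components lie in the span of $W_0,\dots,W_r$. All the $W_j$ vanish where $b$ does, so $b(x_0)\neq0$ and $x_0\in\Omega$. Composing $|v|$ with a suitable smooth function, we obtain a weight $\rho\in C^\infty(\overline\Omega)$ with
\begin{equation}\label{eq:rho}
\max(|v|,1/2)\leq\rho\leq1,\qquad\rho=|v|\ \text{near}\ x_0,\qquad\rho<1\ \text{on}\ \overline\Omega\setminus\{x_0\}.
\end{equation}
The dot product of complex vectors is bilinear. We introduce the compact set
\[
\cA:=\{a\in\mathbb C^{d+1}\ ;\ |a\cdot u|\leq|u|\ \text{for all}\ u\in\R^{d+1}\}.
\]
For $a\in\cA$ and integers $0\leq j\leq K$ with $K\geq1$, \eqref{eq:rho} gives
\begin{equation}\label{eq:powers}
|a\cdot v|\leq\rho,\qquad\big|\Delta\big(b\,(a\cdot v)^j\big)\big|\leq CK^2\rho^j .
\end{equation}
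From now on, $K$ is an integer and all statements are made for $K$ large enough. This threshold and the constants $C,c>0$ depend only on $\Omega$, $f$, $b$, $v$, $r$ and $\rho$.

\subsection{A spectral-type inequality}

We first show that the functions $b(a\cdot v)^K$ detect all the frequencies of $\rho^K\psi$ up to order $K$. For a real function $\psi\in L^2(\Omega)$, set
\[
\cO(\psi):=\sup_{a\in\cA}\Big|\int_\Omega\psi\,b\,(a\cdot v)^K\Big| .
\]

\begin{Lemma}\label{le:sphere}
For every real $\psi\in H^1(\Omega)$, the function $w=\rho^K\psi$ satisfies
\[
\|w\|_2\leq K^C\cO(\psi)+\frac CK\|\nabla w\|_2+e^{-cK}\|\psi\|_2 .
\]
\end{Lemma}

\begin{proof}
We have $v\cdot\partial_iv=0$ at $x_0$, so the differential of $v/|v|$ at $x_0$ is $Dv(x_0)$. Hence $v/|v|$ is a diffeomorphism from a small ball $B$ centered at $x_0$ onto an open subset of an open hemisphere of $\mathbb S^d$. We may assume that $\rho=|v|$ and $b\neq0$ on $\overline B$. Let $\chi\in C_c^\infty(B;[0,1])$ equal $1$ near $x_0$. Equip $\mathbb S^d$ with its uniform probability measure, and define $F_0$ and $F$ by
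\[
\int_{\mathbb S^d}F_0\,\varphi=\int_B\chi\,w\,b\;\varphi(v/|v|)\quad(\varphi\in C(\mathbb S^d)),\qquad F(u):=F_0(u)+(-1)^KF_0(-u).
\]
The two terms of $F$ have disjoint supports, and $\rho\leq e^{-c}$ on the support of $1-\chi$. Therefore
\begin{gather}
\|w\|_2\leq C\|F\|_{L^2}+e^{-cK}\|\psi\|_2,\qquad\|\nabla F\|_{L^2}\leq C\big(\|w\|_2+\|\nabla w\|_2\big),\label{eq:F}\\
M:=\sup_{a\in\cA}\Big|\int_{\mathbb S^d}F(u)(a\cdot u)^K\,du\Big|\leq2\cO(\psi)+Ce^{-cK}\|\psi\|_2 .\label{eq:M}
\end{gather}

Let $\Pi_l$ be the orthogonal projection onto the space $\mathcal H_l$ of complex spherical harmonics of degree $l$. Then $\Pi_lF=0$ if $K-l$ is odd. Let $l\leq K$ with $K-l$ even, and set $j=(K+l)/2$, $\lambda=j/K$ and $\xi(u)=u_1+iu_2$. For $R\in O(d+1)$ and $s\in\R$, the linear form
\[
u\longmapsto\lambda e^{is}\xi(Ru)+(1-\lambda)\overline{\xi(Ru)}
\]
is given by an element of $\cA$. We take the $j$-th Fourier coefficient in $s$ of its $K$-th power. The number $\binom Kj\lambda^j(1-\lambda)^{K-j}$ is the largest term of a binomial distribution, so it is at least $1/(K+1)$. We get
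\[
\Big|\int_{\mathbb S^d}F(u)P(Ru)\,du\Big|\leq(K+1)M,\qquad P:=\xi^l|\xi|^{K-l}.
\]
The $\mathcal H_l$ are pairwise inequivalent irreducible representations of $O(d+1)$. Squaring, averaging over $R$ and using Schur's orthogonality relations, we find
\[
\|\Pi_lF\|_{L^2}^2\,\|\Pi_lP\|_{L^2}^2\leq(K+1)^2M^2\dim\mathcal H_l .
\]
Since $\xi^l\in\mathcal H_l$ and $|\xi|\leq1$, we have $\|\Pi_lP\|_{L^2}\geq\int|\xi|^{K+l}\geq\int|\xi|^{2K}\geq cK^{-d}$. Also $\dim\mathcal H_l\leq CK^d$. Thus $\|\Pi_lF\|_{L^2}\leq K^CM$ for all $l\leq K$, and consequently
\[
\|F\|_{L^2}\leq K^CM+K^{-1}\|\nabla F\|_{L^2}.
\]
We insert \eqref{eq:F} and \eqref{eq:M}, absorb the term $CK^{-1}\|w\|_2$, and decrease $c$.
\end{proof}

\subsection{The elementary control block}

We use the scales
\begin{equation}\label{eq:scales}
\eta:=e^{-(\log K)^2},\qquad\mu_j:=e^{(\log K)^{j+3}}\quad(0\leq j\leq r+1),\qquad\eps:=e^{-(\log K)^{r+5}},
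\end{equation}
and we set $m_K:=\lfloor(\log K)^{1/2}\rfloor$. In the list
\[
K,\quad\eta^{-1},\quad\mu_0,\quad\dots,\quad\mu_{r+1},\quad\eps^{-1},\quad e^{K^{1/10}},
\]
any fixed power of one term is negligible compared with the next term. We use this fact constantly.

\begin{Proposition}\label{pr:block}
Let $a\in\cA$ and let $I$ be a compact interval of length $\ell\in[\eta^{2d+4},\eta]$. There exist
\begin{itemize}
\item a real function $\overline y$ and a complex function $z$ in $C^1(I;H^2\cap H^1_0(\Omega))$, vanishing at both ends of $I$,
\item a real function $\overline h$ and a complex function $q$ in $C^{m_K}(\R)$, supported in $I$,
\item a continuous function $\Theta:I\to[0,1]$ with $\int_I\Theta\geq\ell K^{-2}$,
\end{itemize}
such that
\begin{gather}
\|\overline y\|_\infty+\|\overline h\|_{C^{m_K}}\leq\eta,\qquad
\|\partial_t\overline y-\Delta\overline y-f(\overline y)-\overline hb\|_\infty\leq e^{-K^2},\label{eq:loop}\\
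\|q\|_{C^{m_K}}\leq e^{K^{9/8}},\qquad
\sup_{t\in I}\Big\|\rho^{-K}\Big(\partial_tz-\Delta z-f'(\overline y)z-qb+\Theta\,b\,(a\cdot v)^K\Big)\Big\|_2\leq\eta .\label{eq:probe}
\end{gather}
\end{Proposition}

Estimate \eqref{eq:loop} says that $\overline y$ is almost a trajectory from $0$ to $0$. Estimate \eqref{eq:probe} says that, for the equation linearized around $\overline y$, the scalar input $q$ has almost the same effect as the source $\Theta b(a\cdot v)^K$. The proof occupies Sections~\ref{sec:pot}--\ref{sec:probe}. We now fix its notation.

Write $I=[t_0,t_1]$ and
\[
\beta:=a\cdot v,\qquad p:=2n(r+1),\qquad J:=K^2,\qquad
\theta(t):=\Big(\frac{4(t-t_0)(t_1-t)}{\ell^2}\Big)^{J+1},\qquad\Theta:=\theta^{pK+1}.
\]
Then $\int_I\Theta\geq c\ell K^{-3/2}\geq\ell K^{-2}$.

An \emph{expansion} is a finite sum
\[
A=\sum_{k\in\Z^{r+2}}A_k(t,x)\,e^{ik\cdot\phi},\qquad k=(k_0,\dots,k_{r+1}),\quad\phi=(\phi_0,\dots,\phi_{r+1}),
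\]
where each $A_k$ is a polynomial in $t\in I$ with coefficients in $L^2(\Omega;\mathbb C)$. Its \emph{harmonics} are the $k$ with $A_k\neq0$. The \emph{class} $\cl(k)$ is the largest $j$ such that $k_j\neq0$, and $\cl(0):=0$. An expansion is \emph{of class $j$} if all its harmonics are. Let $\mu=(\mu_0,\dots,\mu_{r+1})$. For any function $A$ of $(t,x,\phi)$, we denote by $A^\flat$ its value at $\phi=t\mu$. We set
\[
\cD:=\mu\cdot\nabla_\phi,\qquad\cR A:=\sum_{k\neq0}(ik\cdot\mu-\Delta)^{-1}A_k\,e^{ik\cdot\phi},
\]
so that $\partial_t(A^\flat)=((\partial_t+\cD)A)^\flat$, and $(\cD-\Delta)\cR A$ is $A$ with its harmonic $0$ removed.

An expansion is \emph{tame} if its degree in $t$ is at most $K^8$ and its harmonics satisfy $|k_j|\leq\mu_j$ for all $j$. In that case,
\begin{equation}\label{eq:tame}
|k\cdot\mu|\geq\tfrac12\mu_{\cl(k)}\quad(k\neq0),\qquad
\sup_I\|\partial_tA_k\|\leq\mu_0^{1/8}\sup_I\|A_k\|,
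\end{equation}
for any norm in $x$. The second bound is Markov's inequality for polynomials, since $2K^{16}/\ell\leq\mu_0^{1/8}$.

Expansions with bounded coefficients are measured by
\[
\|A\|_*:=\sum_k(K/\eps)^{\max(k_0,0)}\|A_k\|_\infty .
\]
This norm satisfies $\|AA'\|_*\leq\|A\|_*\|A'\|_*$ and $\|A^\flat\|_\infty\leq\|A\|_*$. We will also use polynomials in a complex variable $\zeta$ and in $e^{\pm i\phi_1},\dots,e^{\pm i\phi_{r+1}}$. They become expansions through the substitution
\begin{equation}\label{eq:zeta}
\zeta=\eps\,\theta(t)\,e^{i\phi_0},\qquad\text{for which}\qquad\|\zeta\|_*=K,\quad\|\overline\zeta\|_*=\eps,\quad|\zeta|\leq\eps .
\end{equation}

\subsection{Generation of potentials}\label{sec:pot}

The potential we want to produce is
\begin{equation}\label{eq:U0}
U_0:=-ip\mu_0\,\zeta^p\beta .
\end{equation}
The next lemma obtains it from $f'(\alpha b)$, with $\alpha$ independent of $x$, up to a conjugation and up to terms that oscillate much faster than their size.

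\begin{Lemma}\label{le:pot}
There are polynomials $\alpha,\Phi_1,\dots,\Phi_r$ in $\zeta,e^{\pm i\phi_1},\dots,e^{\pm i\phi_{r+1}}$, of degree at most $C$ and divisible by $\zeta$, with the following properties.
\begin{enumerate}
\item The coefficients of $\alpha$ are complex numbers of modulus at most $\mu_r^2$, and all its harmonics have $k_{r+1}$ odd.
\item $\Phi_j$ is of class $j$ and vanishes for $\phi_j=0$. Its coefficients are smooth functions of $x$, with $C^2$ norm at most $\mu_{j-1}^2$.
\item With $\Phi:=\Phi_1+\dots+\Phi_r$ and the substitution \eqref{eq:zeta},
\begin{equation}\label{eq:pot}
f'(\alpha b)-(\partial_t+\cD)\Phi+\Delta\Phi+\nabla\Phi\cdot\nabla\Phi=f'(0)+U_0+\sum_{j=1}^{r+1}R_j,
\end{equation}
where $R_j$ is of class $j$ and $\|R_j\|_*\leq\mu_{j-1}^C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\langle\cdot\rangle_j$ denote the mean in $\phi_j$. The functions $s_\pm(\phi_j):=\sin\phi_j\pm i\sin2\phi_j$ vanish at $0$ and satisfy
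\[
\langle s_\pm\rangle_j=\langle s_\pm^2\rangle_j=0,\qquad\langle s_+s_-\rangle_j=1 .
\]
Let $1\leq j\leq r$. Assume that $U_{j-1}=\sum_{l=0}^{r-j+1}u_lW_l$, where $u_l$ is a polynomial in $\zeta,e^{\pm i\phi_1},\dots,e^{\pm i\phi_{j-1}}$, divisible by $\zeta^{2n(l+1)}$, with constant coefficients bounded by $C\mu_0\cdots\mu_{j-1}$. This is true for $j=1$ by the choice of $p$. Define
\[
\Phi_j:=\zeta^{2n}s_+(\phi_j)W_0+\frac{s_-(\phi_j)}{2\zeta^{2n}}\sum_{l\geq1}u_lW_{l-1},\qquad
U_j:=u_0W_0+\mu_j\partial_{\phi_j}\Phi_j .
\]
Then $\Phi_j$ satisfies the second point, and $U_j$ satisfies the induction hypothesis at the next index. By \eqref{eq:W}, $\langle\nabla\Phi_j\cdot\nabla\Phi_j\rangle_j=\sum_{l\geq1}u_lW_l$, so that
\begin{equation}\label{eq:tele}
U_j-\mu_j\partial_{\phi_j}\Phi_j+\langle\nabla\Phi_j\cdot\nabla\Phi_j\rangle_j=U_{j-1}.
\end{equation}
After $r$ steps, $U_r=uW_0$ with $u$ divisible by $\zeta^{2n}$. If $f_N$ is the leading coefficient of $f$, we set
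\[
\alpha:=\zeta e^{i\phi_{r+1}}+\frac{u}{2nNf_N\,\zeta^{2n-1}}\,e^{-i(2n-1)\phi_{r+1}} .
\]
The first point holds. By the binomial formula, $\langle\alpha^l\rangle_{r+1}=0$ for $1\leq l<2n$, and $\langle\alpha^{2n}\rangle_{r+1}=u/(Nf_N)$. Hence $\langle f'(\alpha b)\rangle_{r+1}=f'(0)+U_r$. Summing \eqref{eq:tele}, we obtain \eqref{eq:pot} with $R_{r+1}=f'(\alpha b)-\langle f'(\alpha b)\rangle_{r+1}$ and, for $j\leq r$,
\[
R_j=\nabla\Phi_j\cdot\nabla\Phi_j-\langle\nabla\Phi_j\cdot\nabla\Phi_j\rangle_j+2\sum_{1\leq l<j}\nabla\Phi_l\cdot\nabla\Phi_j+\Big(\Delta-\partial_t-\sum_{0\leq l<j}\mu_l\partial_{\phi_l}\Big)\Phi_j .
\]
Each $R_j$ depends only on the phases $\phi_0,\dots,\phi_j$ and has mean zero in $\phi_j$, so it is of class $j$. Its bound follows from \eqref{eq:tame} and \eqref{eq:zeta}.
\end{proof}

\subsection{An approximate trajectory from zero to zero}\label{sec:loop}

Here we prove \eqref{eq:loop}. Let $Y^0:=(\alpha+\overline\alpha)b$. We define real expansions $Y^1,\dots,Y^J$ by
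\[
Y^1:=\cR(\Delta Y^0+F^0),\qquad Y^{j+1}:=\cR(F^j-\partial_tY^j)\quad(1\leq j<J),
\]
where $F^j$ is the coefficient of $s^j$ in $f(Y^0+sY^1+\dots+s^JY^J)$. Superscripts on $Y$ and $F$ are indices. The recursion makes sense because $F^j$ only involves $Y^0,\dots,Y^j$.

Since $f$ is odd, all the harmonics of $Y^j$ and $F^j$ have $k_{r+1}$ odd. In particular, the harmonic $0$ never appears. By induction, the degrees of $Y^j$ in $t$ and in $\phi$ are at most $Nj+1$ times those of $Y^0$. They are thus $O(K^4)$, and all these expansions are tame. Also, $Y^j$ vanishes to order at least $J+1-j$ at both ends of $I$.

Put $\lambda:=\mu_{r+1}^{1/2}$. We claim that
\begin{equation}\label{eq:maj}
\sum_{l=1}^j\lambda^l\|Y^l\|_*\leq1\qquad(0\leq j\leq J).
\end{equation}
If this holds for some $j<J$, then $\sum_{l\leq j}\lambda^l\|F^l\|_*\leq C(1+\|Y^0\|_*)^N\leq\mu_r^C$. By \eqref{eq:resinf} and \eqref{eq:tame}, the sum in \eqref{eq:maj} up to $j+1$ is then at most $C\lambda\mu_{r+1}^{-1}\mu_r^C\leq1$. This proves the claim. For $j=J$, it also gives $\sum_{l\geq0}\lambda^l\|F^l\|_*\leq\mu_r^C$.

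The sum $Y:=Y^0+\dots+Y^J$ satisfies
\[
(\partial_t+\cD-\Delta)Y-f(Y)-(\partial_t+\cD)Y^0=\partial_tY^J-\sum_{l\geq J}F^l,
\]
and the norm $\|\cdot\|_*$ of the right-hand side is at most $\mu_r^C\lambda^{-J}\leq e^{-K^2}$. We set
\[
\overline y:=Y^\flat,\qquad\overline h:=\frac d{dt}(\alpha+\overline\alpha)^\flat\ \text{on}\ I,\qquad\overline h:=0\ \text{outside}\ I .
\]
Since $\zeta$ divides $\alpha$, the function $\overline h$ vanishes to order at least $J$ at the ends of $I$, and
\[
\|\overline y\|_\infty\leq\eps\mu_r^C+\lambda^{-1},\qquad\|\overline h\|_{C^{m_K}}\leq\eps\mu_r^C(C\mu_{r+1})^{m_K+1}\leq\eps^{1/2}.
\]
This proves \eqref{eq:loop}. Moreover $\|Y-\alpha b\|_*\leq\eps\mu_r^C+\lambda^{-1}$ by \eqref{eq:zeta} and \eqref{eq:maj}, while $\|\alpha b\|_*\leq\mu_r^C$. Therefore
\begin{equation}\label{eq:Vclose}
\|f'(Y)-f'(\alpha b)\|_*\leq1 .
\end{equation}

\subsection{An interaction of order $K$ in the linearized equation}\label{sec:probe}

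We now prove \eqref{eq:probe}. We look for $z$ as a multiple of $(e^\Phi\cR G)^\flat$, for a tame expansion $G$. By \eqref{eq:pot},
\begin{equation}\label{eq:conj}
\big(\partial_t+\cD-\Delta-f'(Y)\big)(e^\Phi\cR G)=e^\Phi\,(G-\cT G-G_0),
\end{equation}
where $G_0$ is the coefficient of the harmonic $0$ and
\[
\cT G:=\Big(U_0+R_*+\sum_{j=1}^{r+1}R_j+2\sum_{j=1}^r\nabla\Phi_j\cdot\nabla-\partial_t\Big)\cR G,\qquad R_*:=f'(0)+f'(Y)-f'(\alpha b).
\]
By \eqref{eq:Vclose}, $\|R_*\|_*\leq C$.

\paragraph{Step 1: a weighted norm.}
Define weights $\Gamma_m(x)$, $m\in\Z$, by $\Gamma_m=1$ for $m\leq-pK$, $\Gamma_m=\Gamma_0$ for $m\geq0$, and
\[
\frac{\Gamma_{m+1}}{\Gamma_m}=\frac1\eps\Big(\frac j\rho\Big)^{1/p}\qquad\text{if}\quad-pj\leq m<-p(j-1),\quad1\leq j\leq K .
\]
Each $\Gamma_m$ is a constant multiple of $\rho^{-s}$ for some $s\in[0,K]$. We have
\begin{equation}\label{eq:Gamma}
1\leq\frac{\Gamma_{m+1}}{\Gamma_m}\leq\frac K\eps,\qquad
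\Gamma_{-p(K-j)}=\frac{K!}{(K-j)!}\,\eps^{-pj}\rho^{-j}\quad(0\leq j\leq K).
\end{equation}
In particular $\Gamma_0=\gamma^{-1}\rho^{-K}$, where $\gamma:=\eps^{pK}/K!$ satisfies $\gamma^{-1}\leq\exp(CK(\log K)^{r+5})$. We set
\[
\tn G:=\sum_k\Big(\frac{\mu_0}{\mu_{\cl(k)}}\Big)^{1/4}\sup_{t\in I}\|\Gamma_{k_0}G_k(t)\|_2 .
\]

\paragraph{Step 2: splitting of $\cT$.}
Let $\mathcal PG$ be the part of $G$ made of the harmonics $(m,0,\dots,0)$ with $-pK\leq m\leq-p$. Set $\cM G:=U_0\cR\mathcal PG$ and $\cE:=\cT-\cM$. We claim that, for tame $G$,
\begin{equation}\label{eq:ME}
\tn{\cM G}\leq\Big(1+\frac1K\Big)\tn G,\qquad\tn{\cE G}\leq\mu_0^{-1/4}\tn G .
\end{equation}
It is enough to consider $G$ with a single harmonic $k\neq0$.

For the first bound, let $-pK\leq m\leq-p$ and write $m=-pj+l$ with $0\leq l<p$. By the inequality of arithmetic and geometric means,
\[
\eps^p\rho\,\frac{\Gamma_{m+p}}{\Gamma_m}=j^{1-l/p}(j-1)^{l/p}\leq j-\frac lp=\frac{|m|}p,
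\]
with the convention $0^0=1$. Since $|\beta|\leq\rho$, this gives $|U_0|\,\Gamma_{m+p}\leq|m|\mu_0\,\Gamma_m$. We conclude by Lemma~\ref{le:res} with $\nu=m\mu_0$.

For the second bound, let $A$ have a single harmonic $k'$. Lemma~\ref{le:res}, \eqref{eq:tame} and \eqref{eq:Gamma} give
\begin{equation}\label{eq:gain}
\tn{A\,\cR G}+\tn{A\,\nabla\cR G}\leq C\|A\|_*\big(\mu_{\cl(k)}\,\mu_{\cl(k+k')}\big)^{-1/4}\tn G .
\end{equation}
We now bound the ratio $\tn{\cE G}/\tn G$ term by term.
\begin{itemize}
\item If $k'$ has class $j\geq1$, then $k$ or $k+k'$ has class at least $j$. By \eqref{eq:gain}, the terms with $R_j$ and $\nabla\Phi_j$ contribute at most $\mu_{j-1}^C\mu_j^{-1/4}$.
\item By \eqref{eq:gain} and \eqref{eq:tame}, the terms with $R_*$ and $\partial_t$ contribute at most $C\mu_0^{-3/8}$.
\item If $\cl(k)\geq1$, the term with $U_0$ contributes at most $\mu_0^2\mu_1^{-1/2}$, again by \eqref{eq:gain}.
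\item If $k=(m,0,\dots,0)$ with $m\notin[-pK,-p]$, then one of the $p$ ratios forming $\Gamma_{m+p}/\Gamma_m$ equals $1$. So $\Gamma_{m+p}\leq(K/\eps)^{p-1}\Gamma_m$, and the term with $U_0$ contributes at most $CK^p\eps$ by Lemma~\ref{le:res}.
\end{itemize}
This proves \eqref{eq:ME}. The operator $\cM$ raises $k_0$ by $p$, so $\cM^{K+1}=0$. Hence $\cN:=1+\cM+\dots+\cM^K$ is the inverse of $1-\cM$. The first bound in \eqref{eq:ME} did not use tameness, and it gives $\tn{\cN G}\leq CK\tn G$.

\paragraph{Step 3: the input.}
By \eqref{eq:conj}, a source $qb$ becomes $e^{-\Phi}qb$ after conjugation. The factor $e^{-\Phi}$ may be very large in the norm $\|\cdot\|_*$. We therefore concentrate the input near $\phi_1=\dots=\phi_r=0$, where $\Phi$ vanishes.

Let $Q_j:=\lceil\mu_j^{1/8}\rceil$, let $g_j$ be the multiple of $\cos^{2Q_j}(\phi_j/2)$ with mean one, and let $g:=g_1\cdots g_r$. Let $\Xi$ be the Taylor polynomial of degree $J$ of $e^{-\Phi}$ in the variable $\zeta$. Since $\zeta$ divides $\Phi$, it has degree at most $CJ$ in $\phi_1,\dots,\phi_r$. We set
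\[
H^0:=\theta\,b\,e^{-ipK\phi_0},\qquad H:=g\,\Xi\,H^0,
\]
and we claim that
\begin{equation}\label{eq:input}
\tn{H-H^0}\leq\mu_0^{-1}.
\end{equation}

For $|\zeta|\leq2K$ and $\phi_j\in[-\pi,\pi]$, Lemma~\ref{le:pot} gives $|\Phi|\leq\sum_j\mu_{j-1}^3|\phi_j|$. Moreover $0\leq g_j\leq2Q_j^{1/2}e^{-Q_j\phi_j^2/4}$. Hence the mean of $g\,|e^{-\Phi}-1|$ in $(\phi_1,\dots,\phi_r)$ is at most
\[
\prod_{j=1}^r\big(1+C\mu_{j-1}^3Q_j^{-1/2}\big)-1\leq\mu_0^{-2}.
\]
By Cauchy's inequalities, the coefficient of $\zeta^le^{i(k_1\phi_1+\dots+k_r\phi_r)}$ in $g(\Xi-1)$ is bounded by $\mu_0^{-2}(2K)^{-l}$, uniformly in $x$. The Fourier coefficients of $g-1$ are bounded by $1$, and its mean is $0$. Finally, $\eps^l\,\Gamma_{-pK+l}\leq K^l$ by \eqref{eq:Gamma}.

We write $g\Xi-1=g(\Xi-1)+(g-1)$ and sum over $l$. The index $(k_1,\dots,k_r)=0$ contributes at most $C\mu_0^{-2}$ to $\tn{H-H^0}$. Each index of class $j\geq1$ contributes at most $C(\mu_0/\mu_j)^{1/4}$, and there are at most $\prod_{l\leq j}(2Q_l+CJ)\leq\mu_{j-1}\mu_j^{1/8}$ of them. This proves \eqref{eq:input}.

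\paragraph{Step 4: the main term.}
For $0\leq j\leq K$, let
\[
H^j:=\frac{(K-j)!}{K!}\,\eps^{pj}\,\theta^{pj+1}\,b\,\beta^j\,e^{-ip(K-j)\phi_0}.
\]
By \eqref{eq:Gamma}, $\tn{H^j}\leq C$. The last term is $H^K=\gamma\,\Theta\,b\,\beta^K$, and $\cM H^K=0$. For $j<K$, we use the identity
\[
(i\nu-\Delta)^{-1}F=\frac1{i\nu}\big(F+(i\nu-\Delta)^{-1}\Delta F\big),\qquad F=b\beta^j,\quad\nu=-p(K-j)\mu_0 .
\]
In $\cM H^j$, the first term of this identity produces exactly $H^{j+1}$. By \eqref{eq:powers} and Lemma~\ref{le:res}, it follows that $\tn{\cM H^j-H^{j+1}}\leq CK^2/\mu_0$. Now
\[
\cN H-\sum_{j=0}^KH^j=\cN\Big(H-H^0+\sum_{j<K}(\cM H^j-H^{j+1})\Big),
\]
so this difference has norm at most $CK^4/\mu_0$.

We define
\[
G:=\cN\sum_{j=0}^{J-1}(\cE\cN)^jH,\qquad\text{so that}\qquad G-\cT G=H-(\cE\cN)^JH .
\]
The expansion $H$ has degree $O(K^4)$ in $t$, and its harmonics satisfy $|k_j|\leq\mu_j^{1/8}+CK^2$. Each application of $\cE$ or $\cN$ raises the degrees in $t$ and $\phi$ by $O(K^4)$, and there are $O(K^2)$ applications. So all the expansions involved are tame, and \eqref{eq:ME} yields
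\begin{equation}\label{eq:G}
\tn{G-\textstyle\sum_{j}H^j}\leq\mu_0^{-1/8},\qquad\tn{(\cE\cN)^JH}\leq\mu_0^{-J/8}.
\end{equation}
Furthermore $G$ vanishes at both ends of $I$. Indeed, $H$ vanishes there to order $J+1$, and it is differentiated at most $J-1$ times in $t$.

\paragraph{Step 5: conclusion.}
On $I$, we set
\[
z:=\gamma^{-1}(e^\Phi\cR G)^\flat,\qquad q:=\gamma^{-1}\big(\theta\,g\,e^{-ipK\phi_0}\big)^\flat,
\]
and we extend $q$ by zero. Then $\|q\|_{C^{m_K}}\leq\gamma^{-1}\mu_{r+1}^{m_K+1}\leq e^{K^{9/8}}$. By \eqref{eq:conj},
\begin{equation}\label{eq:z}
\partial_tz-\Delta z-f'(\overline y)z=qb\,(e^\Phi\Xi)^\flat-\gamma^{-1}\big(e^\Phi(\cE\cN)^JH\big)^\flat-\gamma^{-1}e^{\Phi^\flat}G_0 .
\end{equation}
We have $|\Phi|\leq1$ for $|\zeta|\leq\eps^{1/2}$. For $|\zeta|\leq\eps$, Cauchy's inequalities then give $|e^\Phi-1|\leq C\eps^{1/2}$ and $|e^\Phi\Xi-1|\leq C\eps^{J/2}$. Together with \eqref{eq:G}, this shows that the sum of the first two terms on the right of \eqref{eq:z} differs from $qb$, in $L^2(\Omega)$, by at most
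\[
Ce^{K^{9/8}}\eps^{J/2}+C\gamma^{-1}\mu_{r+1}\,\mu_0^{-J/8}\leq e^{-K^2}.
\]
This remains negligible after multiplication by $\rho^{-K}\leq2^K$. For the last term, the harmonic $0$ in the first estimate of \eqref{eq:G} gives
\[
\sup_{t\in I}\big\|\rho^{-K}\big(\gamma^{-1}G_0-\Theta\,b\,\beta^K\big)\big\|_2\leq\mu_0^{-1/8}.
\]
Since $|\beta|\leq\rho$, the factor $e^{\Phi^\flat}$ adds at most $C\eps^{1/2}$ to this bound. This proves \eqref{eq:probe} and completes the proof of Proposition~\ref{pr:block}.\qed

\subsection{An observability inequality with a small remainder}

We now assemble the blocks. Let $\cA_K\subset\cA$ be an $\eta$-net of $\cA$ with at most $C\eta^{-2d-2}$ elements. Let $\tau$ be an integer multiple of $\eta$ with
\[
K^{-3/4}\leq\tau\leq2K^{-3/4}.
\]
Divide $[0,\tau]$ into cycles of length $\eta$. Divide each cycle into intervals $I$ of equal length $\ell$, one for each $a\in\cA_K$. Proposition~\ref{pr:block} applies on each $I$, and we denote by $q_I$ the corresponding input. By concatenation we obtain $\overline y$ and $\overline h$ on $[0,\tau]$. They satisfy \eqref{eq:loop}, with $2\eta$ in place of $\eta$, and $\overline y(0)=\overline y(\tau)=0$. The potential $V:=f'(\overline y)$ is bounded independently of $K$.

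\begin{Proposition}\label{pr:obs}
Every real solution of $-\partial_t\psi-\Delta\psi=V\psi$ on $(0,\tau)$ with $\psi(\tau)\in L^2(\Omega)$ satisfies
\begin{equation}\label{eq:obs}
\|\psi(0)\|_2\leq e^K\cQ+e^{-cK}\|\psi(\tau)\|_2,\qquad\text{where}\quad\cQ:=\max_I\Big|\int_I\int_\Omega q_I\,b\,\psi\Big| .
\end{equation}
\end{Proposition}

\begin{proof}
We may assume $\psi(\tau)\neq0$. We have $\|\psi(t)\|_2\leq C\|\psi(\tau)\|_2$ on $[0,\tau]$. Set
\[
w:=\rho^K\psi,\qquad E(t):=\|w(t)\|_2^2,\qquad E^*(t):=\max\{E(s)\ ;\ s\in[0,\tau],\ |s-t|\leq\eta\}.
\]

We first estimate the moments $M_a(t):=\int_\Omega\psi(t)\,b\,(a\cdot v)^K$. Let $I$ be an interval associated with $a\in\cA_K$. Since $z$ vanishes at the ends of $I$, we have $\int_I\int_\Omega\psi\,(\partial_tz-\Delta z-Vz)=0$. Thus \eqref{eq:probe} gives
\[
\Big|\int_I\Theta M_a\Big|\leq\cQ+\eta\,\ell\,\max_IE^{1/2}.
\]
By the equation and \eqref{eq:powers}, we also have $|M_a'|\leq CK^2E^{1/2}$ and $|M_a-M_{a'}|\leq CK|a-a'|E^{1/2}$ for $a,a'\in\cA$. Every $t$ belongs to a cycle, and $\int_I\Theta\geq\ell K^{-2}$. Hence
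\begin{equation}\label{eq:O}
\cO(\psi(t))\leq K^2\ell^{-1}\cQ+CK^2\eta\,E^*(t)^{1/2}\qquad(0\leq t\leq\tau).
\end{equation}

Next, we use the energy identity
\[
-\tfrac12E'+\|\nabla w\|_2^2=\int_\Omega\big(K^2|\nabla\log\rho|^2+V\big)w^2 .
\]
By Lemma~\ref{le:sphere}, there is $c_1>0$ such that $\|\nabla w\|_2^2\geq c_1K^2E-K^C\cO(\psi)^2-e^{-cK}\|\psi\|_2^2$. Since $\nabla\rho(x_0)=0$, we have $|\nabla\log\rho|^2\leq c_1/4$ in a fixed neighborhood of $x_0$. Outside this neighborhood, $|w|\leq e^{-cK}|\psi|$. With \eqref{eq:O}, we obtain a constant $c_2\in(0,1/2)$ such that
\begin{equation}\label{eq:ode}
-E'+c_1K^2E\leq E^*+S,\qquad S:=\mu_0\cQ^2+e^{-c_2K}\|\psi(\tau)\|_2^2 .
\end{equation}
Let $\Lambda(t):=e^{-K^{7/4}(\tau-t)}E(\tau)+S$ and $L:=\max_{[0,\tau]}E/\Lambda$. We have $\Lambda(s)\leq e^{K^{7/4}|s-t|}\Lambda(t)$, and in particular $E^*\leq2L\Lambda$. Integrating \eqref{eq:ode} backward from $\tau$ gives
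\[
E(t)\leq e^{-c_1K^2(\tau-t)}E(\tau)+(2L+1)\int_t^\tau e^{-c_1K^2(s-t)}\Lambda(s)\,ds\leq\Big(1+\frac{C(2L+1)}{K^2}\Big)\Lambda(t).
\]
Thus $L\leq2$. Since $K^{7/4}\tau\geq K$, it follows that $E\leq4S$ on $[0,\tau/2]$.

Finally, let $\omega_0\subset\Omega$ be a fixed ball centered at $x_0$ on which $\rho^2\geq e^{-c_2/2}$. Theorem~\ref{th:FI} on $(0,\tau/2)$ yields
\[
\|\psi(0)\|_2^2\leq4\,e^{CK^{3/4}}e^{c_2K/2}\big(\mu_0\cQ^2+e^{-c_2K}\|\psi(\tau)\|_2^2\big),
\]
which implies \eqref{eq:obs}.
\end{proof}

\subsection{A time iteration}

By duality, Proposition~\ref{pr:obs} gives a contraction of the state for the nonlinear equation. Set $\delta_K:=\exp(-K^{5/4})$.

\begin{Proposition}\label{pr:step}
If $\|y_0\|_\infty\leq\delta_K$, there is $h\in C_c^\infty(0,2\tau)$ such that the solution of \eqref{eq:main} exists on $[0,2\tau]$ and
\[
\|h\|_{C^{m_K}}\leq\frac1K,\qquad\|y\|_\infty\leq\frac1K,\qquad\|y(2\tau)\|_\infty\leq e^{-cK}\delta_K .
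\]
\end{Proposition}

\begin{proof}
By \eqref{eq:obs} and the Hahn--Banach theorem over $\R$, there are complex numbers $\lambda_I$ and a function $y_*\in L^2(\Omega)$ such that
\[
\sum_I|\lambda_I|\leq e^K\|y_0\|_2,\qquad\|y_*\|_2\leq e^{-cK}\|y_0\|_2,
\]
and such that $h_1:=\operatorname{Re}\sum_I\lambda_Iq_I$ satisfies, for every solution $\psi$ of the adjoint equation,
\[
\int_\Omega y_0\,\psi(0)+\int_0^\tau\!\!\int_\Omega h_1\,b\,\psi=\int_\Omega y_*\,\psi(\tau).
\]
This means that the solution of $\partial_ty_1-\Delta y_1=Vy_1+h_1b$ with $y_1(0)=y_0$ satisfies $y_1(\tau)=y_*$. By \eqref{eq:probe},
\[
\|h_1\|_{C^{m_K}}+\|y_1\|_\infty\leq Ce^{K+K^{9/8}}\delta_K\leq\delta_K^{3/4}.
\]
The function $\overline h+h_1$ belongs to $C^{m_K}(\R)$ and is supported in $[0,\tau]$. After a slight contraction of its support and a mollification, we get $h\in C_c^\infty(0,\tau)$ with $\|h-\overline h-h_1\|_{C^{m_K}}\leq\delta_K^2$.

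By \eqref{eq:loop} and Taylor's formula, $\overline y+y_1$ solves \eqref{eq:main} with the control $h$, up to a source bounded by $C(\delta_K^{3/2}+e^{-K^2})\leq C\delta_K^{3/2}$. By Lemma~\ref{le:stab}, $y$ exists on $[0,\tau]$ and $\|y-\overline y-y_1\|_\infty\leq C\delta_K^{3/2}$. Since $\overline y(\tau)=0$, we find
\[
\|y(\tau)\|_\infty\leq C\delta_K^{3/4},\qquad\|y(\tau)\|_2\leq Ce^{-cK}\delta_K .
\]
On $(\tau,2\tau)$ the control vanishes, and the second point of Lemma~\ref{le:stab} gives $\|y(2\tau)\|_\infty\leq C\tau^{-d/4}e^{-cK}\delta_K$. We conclude by decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Let $T$, $m$ and $\kappa$ be given. Take $K_j:=j^2$, and let $\tau_j\leq2j^{-3/2}$ be the corresponding times. Since $\delta_{K_j}=\exp(-j^{5/2})$, we have $e^{-cK_j}\delta_{K_j}\leq\delta_{K_{j+1}}$ for large $j$. Choose $j_0$ such that this inequality and Proposition~\ref{pr:step} hold for all $j\geq j_0$, and such that
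\[
T':=\sum_{j\geq j_0}2\tau_j\leq T,\qquad m_{K_{j_0}}\geq m,\qquad1/K_{j_0}\leq\kappa .
\]
Let $\|y_0\|_\infty\leq\delta:=\delta_{K_{j_0}}$. We apply Proposition~\ref{pr:step} with $K=K_{j_0},K_{j_0+1},\dots$ on consecutive intervals of lengths $2\tau_j$. This defines a smooth control and a solution on $[0,T')$.

On the interval of index $j$, the state and the derivatives of $h$ up to order $m_{K_j}$ are bounded by $1/K_j$. Since $m_{K_j}\to\infty$, all the derivatives of $h$ tend to $0$ as $t\to T'$, and so does $\|y(t)\|_\infty$. We extend $h$ and $y$ by zero after $T'$. Then $h\in C^\infty(\R)$, and $y$ solves a heat equation with a bounded right-hand side on $(0,T)$. It is therefore the weak solution of \eqref{eq:main}, and it has all the required properties.
\end{proof}

\section{Proof of Theorem~\ref{th:1}}\label{sec:4}

Let $\mathcal G$ be the set of profiles $b\in\cB$ such that
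\begin{enumerate}
\item[(a)] $W_1=|\nabla W_0|^2$ attains its maximum at a unique point $x_0$, where its Hessian is negative definite;
\item[(b)] the vectors $\nabla W_3(x_0),\dots,\nabla W_{d+2}(x_0)$ are linearly independent.
\end{enumerate}
A unique nondegenerate maximum point persists under small $C^2$ perturbations and moves continuously. Hence $\mathcal G$ is open. By Theorem~\ref{th:2}, it remains to show that \eqref{eq:H} holds on $\mathcal G$ and that $\mathcal G$ is dense.

\paragraph{Step 1: the profiles in $\mathcal G$ satisfy \eqref{eq:H}.}
For $s>0$, define $v=(v_0,\dots,v_d)$ by
\[
v_0:=W_1,\qquad v_j:=s\Big(W_{j+2}-\frac{W_{j+2}(x_0)}{W_1(x_0)}\,W_1\Big)\quad(1\leq j\leq d).
\]
For $j\geq1$, we have $v_j(x_0)=0$ and $\nabla v_j(x_0)=s\nabla W_{j+2}(x_0)$. So $Dv(x_0)$ is injective by (b). By (a) and $W_1\geq0$,
\[
|v(x)|^2\leq|v(x_0)|^2-(c-Cs^2)|x-x_0|^2\qquad(x\in\overline\Omega).
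\]
Thus \eqref{eq:H} holds for small $s$.

\paragraph{Step 2: density of condition (a).}
Let $b\in\cB$ be nonzero, let $x_0$ be a maximum point of $W_1$, and put $X:=\nabla W_0(x_0)\neq0$. Then $b\neq0$ on a closed ball $\overline B$ centered at $x_0$. For small $\varphi\in C_c^\infty(B)$, replacing $W_0$ by $W_0+\varphi$ amounts to replacing $b$ by $b(1+\varphi/W_0)^{1/(2n)}$ in $B$. It is therefore enough to perturb $W_0$ inside $B$.

The gradient of $x_1e^{-|x|^2}$ is a unit vector at the origin. Its norm is at most $e^{-|x|^2}$ for $|x|\leq1$, and at most $2e^{-3/2}<1/2$ for $|x|\geq1$. We cut this function off far from the origin, then rotate, rescale and translate it. This gives $\varphi\in C_c^\infty(B)$ with
\[
\nabla\varphi(x_0)=X/|X|,\qquad|\nabla\varphi(x)|\leq1-c|x-x_0|^2\quad(x\in\overline\Omega).
\]
For every $s>0$, we then have $|\nabla(W_0+s\varphi)|\leq|X|+s-cs|x-x_0|^2$, with equality at $x_0$. Hence (a) holds after an arbitrarily small perturbation.

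\paragraph{Step 3: density of condition (b).}
Assume (a) and set again $X=\nabla W_0(x_0)$. By induction on $j\geq2$,
\[
W_j=2\,D^jW_0[\nabla W_0,\dots,\nabla W_0]+\text{a polynomial in the derivatives of $W_0$ of order at most $j-1$}.
\]
Let $j\geq3$, let $P$ be a small homogeneous polynomial of degree $j+1$, and let $\chi\in C_c^\infty(B)$ equal $1$ near $x_0$. We add $\chi(x)P(x-x_0)$ to $W_0$. The derivatives of $W_1$ of order at most $2$ at $x_0$ do not change, so (a) still holds with the same point $x_0$. The vectors $\nabla W_l(x_0)$ with $l<j$ do not change either. The vector $\nabla W_j(x_0)$ is increased by $2\nabla(X\cdot\nabla)^jP$, which can be any small vector of $\R^d$. Doing this successively for $j=3,\dots,d+2$, we obtain (b). Hence $\mathcal G$ is dense, and Theorem~\ref{th:1} is proved.\qed

\end{document}
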